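\documentclass[aps,prl,reprint,nofootinbib]{revtex4-2}

\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}
\hypersetup{hidelinks}

\newcommand{\polylog}{\operatorname{polylog}}
\newcommand{\dd}{\mathrm{d}}
\newcommand{\Fock}{\mathcal{F}}

\theoremstyle{definition}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}

\begin{document}

\title{Preparing the Laughlin State in Polylogarithmic Depth}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the $N$-electron Laughlin state at filling $1/3$ on the sphere
is prepared to accuracy $\varepsilon$ by a quantum circuit of depth
$\polylog(N/\varepsilon)$ with $N\polylog(N/\varepsilon)$ gates. The circuit
is an entanglement renormalization scheme, each stage of which doubles the
particle number by geometrically local operations. The proof extends the
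recently established gap of the Haldane pseudopotential to slowly varying
one-body weights of arbitrary contrast. It involves no thin-cylinder limit
and no unproved gap assumption.
\end{abstract}

\maketitle

Every electron of the Laughlin liquid at filling $1/3$ acts on the others
like three flux quanta~\cite{Laughlin,Read}. On the sphere~\cite{Haldane},
whose points we represent by unit vectors
$x=(\cos\frac\theta2,e^{i\varphi}\sin\frac\theta2)\in\mathbb C^2$, the
normalized wavefunction is $\Psi_N\propto\prod_{i<j}[x_i,x_j]^3$ with
$[x,y]=\det(x,y)$, and the statement reads
\begin{equation}\label{eq:flux}
\Psi_{N+1}(w,x_1,\dots,x_N)\propto
\prod_{i=1}^N[w,x_i]^3\,\Psi_N(x_1,\dots,x_N).
\end{equation}
This identity underlies proposals to grow the liquid one particle at a
time~\cite{Grusdt}. Its operator form, in which a local annihilator
implements three flux insertions, determines the Hall conductance on thin
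cylinders~\cite{BSSW}.

Whether a quantum computer can prepare $\Psi_N$ efficiently has remained
open. Latorre, Pic\'o and Riera gave a circuit for filling
one~\cite{Latorre}, and the lack of an efficient circuit at fractional
filling was pointed out in~\cite{Kaicher}. Circuits of linear or constant
depth exist for the simplified states of the thin-cylinder
limit~\cite{Rahmani,Xu}. For the isotropic state there are constructions for
a few particles~\cite{small}, and matrix product representations whose bond
dimension grows exponentially with the circumference~\cite{ZaletelMong}. To
our knowledge, no polynomial bound on the number of gates was known.
A sharper question is whether $\Psi_N$ admits entanglement
renormalization~\cite{Vidal}. Swingle and McGreevy argued that topological
liquids can be doubled in size by quasi-local unitaries~\cite{SM,SMX}. For
chiral phases this has been carried out in models solvable by free
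fermions~\cite{SM,Wen,Chu19,Chu23}, with the fractional quantum Hall case
left as an open problem~\cite{Wen,Chu19}.

Here we answer both questions affirmatively for the $1/3$ state on the
sphere. We apply~\eqref{eq:flux} at many points simultaneously and show that
each application is realized by a small local circuit. The resulting number
of gates is optimal up to logarithmic factors.

\paragraph{The state and its parent Hamiltonian.}
The lowest Landau level at flux $Q$ is the space $V_Q$ of homogeneous
polynomials of degree $Q$ on $\mathbb C^2$. We view it as a subspace of
$L^2=L^2(S^2,(Q+1)\sigma)$, where $\sigma$ is the uniform probability
measure. The orbitals
\[
e_k=\tbinom Qk^{1/2}\cos^{Q-k}\tfrac\theta2\,\sin^k\tfrac\theta2\,
e^{ik\varphi},\qquad 0\le k\le Q,
\]
form an orthonormal basis, and $\Psi_N\in\bigwedge^NV_{3(N-1)}$. We measure
distances by $d(x,y)=\sqrt Q\times(\text{angle between $x$ and $y$})$, so
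that the magnetic length is of order one. We write $\Fock(V)$ for the
fermionic Fock space over $V$, $c(h)$ for the annihilator of $h\in V$, and
$\Gamma(T)=\bigoplus_nT^{\otimes n}$. The constants $C,c>0$ do not depend on
the system size and may change from line to line.

Rotating $e_0,e_1$ to a point $y$ gives the orthonormal pair
\[
\kappa^0_y(x)=\langle y,x\rangle^Q,\qquad
\kappa^1_y(x)=\sqrt Q\,\langle y,x\rangle^{Q-1}[y,x],
\]
with Gaussian decay in $d(x,y)$. The pairing $\langle\kappa^0_y,f\rangle$ is
the value $f(y)$, and $\langle\kappa^1_y,f\rangle$ is $Q^{-1/2}$ times the
derivative of $f$ at $y$ in the direction orthogonal to $y$. By Schur's
lemma, the sum over all pairs of the projector onto relative angular momentum
one is
\[
H_Q=\int c^*(\kappa_y^0)c^*(\kappa^1_y)c(\kappa^1_y)c(\kappa^0_y)\,\dd y,
\]
where $\dd y=(2Q-1)\dd\sigma(y)$. For $Q=3(N-1)$, its kernel in the
$N$-particle sector is $\mathbb C\Psi_N$~\cite{Haldane}. We use the gap
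theorem of~\cite[Thm.~1.1]{Gap} (see also~\cite{SDP}): for all sufficiently
large $Q$,
\begin{equation}\label{eq:gap}
H_Q^2\ge\tfrac1{25}H_Q\qquad\text{on all of }\Fock(V_Q).
\end{equation}

\paragraph{Circuits for the Laughlin state.}
We encode $\Psi_N$ in $3N-2$ qubits, which hold the occupation numbers of the
orbitals. Gates may act on any two qubits.

\begin{theorem}\label{thm:main}
For $N\ge2$ and $0<\varepsilon\le\frac12$ there is a unitary circuit of depth
$\polylog(N/\varepsilon)$, with $N\polylog(N/\varepsilon)$ gates and qubits,
that maps $|0\cdots0\rangle$ to within distance $\varepsilon$ of the product
of $\Psi_N$ with a state of the ancillas. A randomized classical algorithm
outputs the circuit in expected time polynomial in $N/\varepsilon$.
\end{theorem}

Any such circuit has to flip $N$ qubits, so at least $N/2$ gates are needed.

Theorem~\ref{thm:main} follows from a statement in real space. Fix
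$N,\varepsilon$ and put $L=\log(N/\varepsilon)$. A quantity is \emph{polylog}
if it is bounded by a polynomial in $L$. An error is \emph{negligible},
written $\approx$, if it can be made smaller than $e^{-sL}$, for any
prescribed constant $s$, by increasing the constants in our cutoffs. A sum of
polynomially many negligible errors is negligible.

A \emph{grid} is a finite family $\Lambda$ of points of the sphere, each
carrying one fermion mode. For a weight $a:\Lambda\to\mathbb C$, let
$\Psi_n[a]\in\bigwedge^n\ell^2(\Lambda)$ be the normalized vector with
amplitudes proportional to
\[
\prod_ia(x_i)\prod_{i<j}[x_i,x_j]^3 .
\]
Below we construct grids $\Lambda_n$ with $O(nL^2)$ sites and quadrature
weights $p^{(n)}$ such that $\Phi_n:=\Psi_n[\sqrt{p^{(n)}}]$ is, up to a
negligible error, the image of $\Psi_n$ under a one-particle isometry.

A \emph{patch} is a parity-preserving unitary that acts on the modes in a
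disc of polylog radius and on its own ancilla qubits, and that consists of
polylog many gates when these modes are written as qubits. A \emph{layer} is
a product of patches with disjoint supports.

\begin{theorem}\label{thm:double}
There is a constant $n_0$ with the following property. If
$n_0\le N_1<N_2\le\min(2N_1,N)$, then a product of polylog many layers maps
$\Phi_{N_1}$ to $\Phi_{N_2}$ up to a negligible error. Initially, the modes
of $\Lambda_{N_2}$ are empty and $N_2-N_1$ auxiliary modes are occupied. At
the end, all modes outside $\Lambda_{N_2}$ are empty and all ancilla qubits
are back in $|0\rangle$.
\end{theorem}

The construction is best described in reverse. By~\eqref{eq:flux}, removing
electrons at well-separated points $w_1,\dots,w_M$ leaves a Laughlin state
with fewer particles and with the weight $\prod_j[w_j,x]^3$. For evenly
distributed points, the modulus of this weight varies slowly, apart from a
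zero at each $w_j$. We fill in the zeros and then flatten the weight one site
at a time. Each of these steps is a local filter, that is, a non-unitary
local operation, which succeeds with probability bounded below. A filter
acting on a gapped frustration-free ground state can be replaced by a patch.

Circuits of polylogarithmic depth for tensor network states were obtained
along similar lines in~\cite{GMC}, building on~\cite{STV}, under the
hypothesis that all intermediate parent Hamiltonians are gapped. In our
setting the intermediate gaps are proved, in Proposition~\ref{prop:gap}. We
first construct the grids, then establish the gap and the replacement of
filters, and finally prove the two theorems.

\paragraph{Sampling the Landau level.}
Let $b=\lceil CL\rceil$ with $C$ large, $t=\lceil b\sqrt n\rceil$, and
$\theta_j=(j-\frac12)\pi/t$ for $1\le j\le t$. The grid $\Lambda_n$ has
$m_j=\lceil t\sin\theta_j\rceil+b$ sites on the ring $\theta=\theta_j$, at
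longitudes $\varphi\in(2\pi/m_j)\mathbb Z$. Each has weight
$p_x=p^{(n)}_x=\omega_j/m_j$, where
\[
\omega_j=\frac1t\Big(1-2\sum_{1\le m\le t/2}
\frac{\cos2m\theta_j}{4m^2-1}\Big).
\]
These are the weights of Fej\'er's rule~\cite{Fejer}, which integrates
polynomials in $\cos\theta$ of degree less than $t$ exactly against $\sigma$.
The bracket differs from $\frac\pi2\sin\theta_j$ by at most
$1/t\le\sin\theta_j$. Hence $p_x$ is comparable to the area of the
latitude--longitude cell of $x$. For $Q$ comparable to $n$, these cells have
diameter $O(1/b)$, and $cb^{-3}\le np_x\le Cb^{-2}$.

Define $J:V_Q\to\ell^2(\Lambda_n)$ by $(Jf)(x)=\sqrt{(Q+1)p_x}\,f(x)$. Then
\begin{equation}\label{eq:sampling}
\|J^*J-1\|\le Cn^2e^{-cb}\qquad(Q\le3n),
\end{equation}
which is negligible. Indeed, $k\mapsto|e_k(\theta_j)|^2$ is a binomial
distribution with mean $Q\sin^2(\theta_j/2)$ and variance at most
$m_j^2/b^2$. Bernstein's inequality gives $|e_k(\theta_j)|\le2e^{-cb}$ unless
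\begin{equation}\label{eq:window}
|k-Q\sin^2(\theta_j/2)|<m_j/2 .
\end{equation}
Ring $j$ contributes to $\langle Je_k,Je_l\rangle$ only if $m_j$ divides
$k-l$, and for $k\ne l$ one of the two indices then
violates~\eqref{eq:window}. For the diagonal entries, note that $|e_k|^2$ is
a polynomial in $\cos\theta$ whose continuation to $\theta+is$ is bounded by
$(\cosh s)^Q\le e^{Qs^2/2}$. Its Fourier coefficients of order $m\ge t$ are
therefore at most $e^{-m^2/2Q}\le e^{-b^2/6}$, and the remaining terms are
integrated exactly. This proves~\eqref{eq:sampling}, and with it
$\Phi_n\approx\Gamma(J)\Psi_n$.

\paragraph{The gap for slowly varying weights.}
Let $\Lambda$ now be any grid. We call a weight \emph{$\eta$-regular} at flux
$Q$ if it has the form $a=\sqrt\mu\,e^v$, where $v:S^2\to\mathbb R$ is
$\eta$-Lipschitz with respect to $d$, and where $\mu\ge0$ is such that
\[
(Jf)(x)=\sqrt{\mu_x}f(x)\quad\text{satisfies}\quad\|J^*J-1\|\le\eta
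\]
on $V_Q$. The oscillation of $v$ is not restricted. We always take $\eta$
small, and all constants in this part are independent of $\eta$, $Q$,
$\Lambda$ and $a$. Applying $J$ to $\kappa^0_y$ shows that every unit disc
has $\mu$-mass at most $C$.

The deformed Landau level is $W=aV_Q\subset\ell^2(\Lambda)$. Let $\Pi$ be the
orthogonal projection onto it. We first check that $\Pi$ decays
exponentially. Call an operator $T$ between any two of the spaces
$\ell^2(\Lambda)$, $L^2$ \emph{short-ranged} if
$\|e^\phi Te^{-\phi}\|\le C$ for all real $c$-Lipschitz functions $\phi$. The
Schwarz lemma for $z\mapsto e^{z\phi}Te^{-z\phi}$ then gives
\begin{equation}\label{eq:CT}
\|e^\phi Te^{-\phi}-T\|\le C\operatorname{Lip}(\phi).
\end{equation}
Products and adjoints of short-ranged operators are short-ranged. So is
$h(T)$, if $T$ is self-adjoint and $h$ is a fixed function that is
holomorphic within a fixed distance of its spectrum. This follows
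from~\eqref{eq:CT} and the Cauchy formula~\cite{CombesThomas}.

By the Schur test, $J$ is short-ranged when extended by zero on $V_Q^\perp$.
The spectrum of $JJ^*$ lies in $\{0\}\cup[1-\eta,1+\eta]$. Hence the left
inverse $J^+=J^*h(JJ^*)$, with $h(z)=1/z$ near $1$ and $h=0$ near $0$, is
short-ranged, and $J^+=J^*+O(\eta)$. The idempotent $T=e^vJJ^+e^{-v}$ has
range $W$ and lies within $O(\eta)$ of the orthogonal projection $JJ^+$. Thus
$\Pi$ is the spectral projection of $TT^*$ near $1$. It is short-ranged, and
$\Pi=JJ^++O(\eta)$. Since $e^vf=e^vJ^+e^{-v}(af)$, we also obtain
\begin{equation}\label{eq:norms}
\|e^vf\|_{L^2}\le(1+C\eta)\|af\|\qquad(f\in V_Q).
\end{equation}

For $y\in S^2$ and $i=0,1$ put
$k^i_y=\Pi\,e^{v(y)-v}(J^+)^*\kappa_y^i\in W$. These vectors satisfy
\begin{equation}\label{eq:k}
\begin{gathered}
\langle k_y^i,af\rangle=e^{v(y)}\langle\kappa^i_y,f\rangle,\qquad
\|e^{c\,d(y,\cdot)}k^i_y\|\le C,\\
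\langle k^i_y,k^j_y\rangle=\delta_{ij}+O(\eta),
\end{gathered}
\end{equation}
the last because $k_y^i=J\kappa^i_y+O(\eta)$. For $d(y,z)\le1$ and a suitable
phase $\alpha$, the difference $\kappa^0_y-e^{i\alpha}\kappa_z^0$ has
exponentially weighted norm $O(d(y,z))$. Therefore
\begin{equation}\label{eq:lip}
\|k^0_y-e^{i\alpha}k^0_z\|\le Cd(y,z).
\end{equation}
Finally, $\Pi\delta_x=\sqrt{\mu_x}\,k_x^0$ for $x\in\Lambda$. The occupation
number $\hat n_x$ of a site thus obeys
\begin{equation}\label{eq:density}
\langle\psi,\hat n_x\psi\rangle=\mu_x\|c(k^0_x)\psi\|^2\le2\mu_x
\end{equation}
for every unit vector $\psi\in\Fock(W)$.

The parent Hamiltonian on $\Fock(W)$ is
\[
H_a=\int B_y^*B_y\,\dd y,\qquad B_y=c(k^1_y)c(k^0_y).
\]
By~\eqref{eq:k}, its kernel is $\Gamma(a)\ker H_Q$.

\begin{proposition}\label{prop:gap}
There are $\eta>0$ and $Q_1$ such that, for $Q\ge Q_1$ and every
$\eta$-regular weight $a$, the operator $H_a$ has no eigenvalue in
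$(0,\lambda)$, where $\lambda=1/50$.
\end{proposition}

Earlier gap bounds for deformed Landau levels~\cite{LiuZhu,Micro} depend on
the overall contrast of the weight or of its projection to the Landau level,
and in our application this contrast is unbounded. Stability under weak
potentials is proved in~\cite{Stability}. We show that a low-lying eigenvalue
would produce an excitation of bounded size, which can be moved to the
undeformed sphere. The argument uses the particle-removal identity
of~\cite{WMS,LNWY}, energy filtering~\cite{Hastings}, and a particle-loss
dilation as in~\cite{LiuZhu}.

\begin{proof}
Let $Q\ge1/\eta$ be large enough for~\eqref{eq:gap}, and suppose that $H_a$
has an eigenvalue in $(0,\lambda)$. Deform $v$ linearly to zero. Then deform
$\mu$ linearly to a positive quadrature rule with $J^*J=1$, after adding its
nodes to the grid. All weights on this path are $\eta$-regular, and at its
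end $H_a$ is unitarily equivalent to $H_Q$. The dimension of the kernel is
constant, so the smallest positive eigenvalue is continuous. We may therefore
assume that the smallest positive eigenvalue of $H=H_a$ equals $\lambda$. Let
$P$ be the projection onto $\ker H$.

\emph{Propagation.} Let $A_y$ stand for any of the four fields $c(k_y^i)$,
$c^*(k_y^i)$, and let $\tau_t$ be the Heisenberg evolution. By~\eqref{eq:k},
$[H,A_y]$ is an integral over $z$ of cubic monomials in the fields at $z$,
with coefficients $O(e^{-cd(y,z)})$. For fixed $x$, the Leibniz rule shows
that $E(t,y)=\max\|\{\tau_{\pm t}(A_y),A_x\}\|$ obeys
\[
E(t,y)\le Ce^{-cd(x,y)}+C\!\int_0^t\!\!\int e^{-cd(y,z)}E(s,z)\,\dd z\,\dd s .
\]
Gr\"onwall's inequality for $\sup_ye^{cd(x,y)/2}E(t,y)$ yields a
Lieb--Robinson bound (cf.~\cite{BDN}),
\begin{equation}\label{eq:LR}
\|\{\tau_t(A_y),A_x\}\|\le C\min\big(1,e^{C|t|-cd(x,y)}\big).
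\end{equation}

\emph{A localized excitation.} Let $\psi$ be an $n$-particle unit vector with
$H\psi=\lambda\psi$, and abbreviate $c_x=c(k^0_x)$ for $x\in\Lambda$. The sum
$\sum_x\mu_xc_x^*c_x$ is the particle number, and $c_x$ commutes with $B_y$.
Hence $\sum_x\mu_x\langle c_x\psi,Hc_x\psi\rangle=(n-2)\lambda$. Since
$H\ge\lambda(1-P)$, it follows that
\begin{equation}\label{eq:two}
\sum_x\mu_x\|Pc_x\psi\|^2\ge2 .
\end{equation}
Fix a smooth function $\hat\zeta(s)=\int\zeta(t)e^{its}\dd t$ supported in
$[\lambda/2,3\lambda/2]$ with $\hat\zeta(\lambda)=1$, and set
$O_x=\int\zeta(t)\tau_t(c^*_x)\,\dd t$. Then
\[
O_xP=\hat\zeta(H)c_x^*P,\quad O_x^*P=0,\quad PO_x^*\psi=Pc_x\psi .
\]
As $\zeta$ decays faster than any power, \eqref{eq:LR} gives
\begin{equation}\label{eq:decay}
\|\{O_x^*,O_y\}\|,\ \|[B_y,O_x]\|\le C(1+d(x,y))^{-6}.
\end{equation}
Let $\gamma=\max_x\|O_xP\|$. Because $PO_x^*O_yP=P\{O_x^*,O_y\}P$, the norm
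of this operator is bounded both by $\gamma^2$ and by~\eqref{eq:decay}, and
thus by $C\gamma(1+d(x,y))^{-3}$. By~\eqref{eq:two}, the column operator
$(\sqrt{\mu_x}PO_x^*)_x$ has squared norm at least $2$. The Schur test now
gives
\[
2\le\sup_x\sum_y\mu_y\|PO_x^*O_yP\|\le C\gamma .
\]
So there are a site $x$ and a unit vector $\psi_0\in\ker H$ with
$\|O_x\psi_0\|\ge c$. Since $B_y\psi_0=0$, the unit vector
$\chi=O_x\psi_0/\|O_x\psi_0\|$ satisfies
\begin{equation}\label{eq:chi}
\|(H-\lambda)\chi\|\le\frac\lambda2,\qquad
\|B_y\chi\|\le\frac C{(1+d(x,y))^6}.
\end{equation}

\emph{Transfer to the undeformed sphere.} Put $q=\lceil\eta Q\rceil$,
$Q'=Q+q$, $g(y)=\langle x,y\rangle^q$ and $G(y)=g(y)e^{v(x)-v(y)}$. Writing
$d=d(x,y)$, we have $|G(y)|\le e^{\eta d-\eta d^2/8}\le e^{2\eta}$. Moreover
$|G(y)|\to1$ as $\eta\to0$, uniformly for bounded $d$. By~\eqref{eq:norms},
the map
\[
A:W\to V_{Q'},\qquad A(af)=\vartheta\,e^{v(x)}gf,
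\]
is a contraction for a suitable $\vartheta=1-O(\eta)$. Let primes denote the
undeformed objects at flux $Q'$. The pairing of $f_1\wedge f_2$ with
$\kappa^0_y\wedge\kappa^1_y$ is $Q^{-1/2}$ times the Wronskian of $f_1,f_2$
at $y$. Multiplying both polynomials by $g$ multiplies the Wronskian by
$g(y)^2$. Hence
\begin{equation}\label{eq:wronski}
A^*\kappa'^0_y\wedge A^*\kappa'^1_y=\overline{\beta_y}\;k^0_y\wedge k^1_y,
\end{equation}
with $\beta_y=\vartheta^2\sqrt{Q/Q'}\,G(y)^2$.

Let $U:\Fock(W)\to\Fock(V_{Q'}\oplus W)$ be the second quantization of the
isometry $(A,\sqrt{1-A^*A})$. For $h\in V_{Q'}$ we have $c(h)U=Uc(A^*h)$ and
\begin{equation}\label{eq:creation}
\|c^*(h)U-Uc^*(A^*h)\|^2\le\|h\|^2-\|A^*h\|^2 .
\end{equation}
In particular $B_y'U=\beta_yUB_y$ for every $y$, so that
\[
(H_{Q'}U-UH)\chi=\!\int\!\Big(\tfrac{2Q'-1}{2Q-1}\beta_yB_y'^*U-UB_y^*\Big)
B_y\chi\,\dd y .
\]
The bracket has norm at most $C$. We claim that it tends to zero as
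$\eta\to0$, uniformly for bounded $d(x,y)$. Indeed, $|\beta_y|\to1$, and
by~\eqref{eq:k} the vector~\eqref{eq:wronski} has norm $1-o(1)$. Since $A$ is
a contraction, $\|A^*\kappa'^i_y\|\to1$ for $i=0,1$.
Then~\eqref{eq:creation} gives $B'^*_yU=\overline{\beta_y}UB_y^*+o(1)$, as
claimed.

By the second bound in~\eqref{eq:chi}, the integral tends to zero as
$\eta\to0$, uniformly in $Q$ and $a$. For small $\eta$, the first bound
in~\eqref{eq:chi} therefore gives $\|(H_{Q'}-\lambda)U\chi\|<\lambda$. Thus
$H_{Q'}$ has an eigenvalue in $(0,2\lambda)$, which
contradicts~\eqref{eq:gap}.
\end{proof}

\paragraph{Replacing filters by patches.}
From now on $\eta$ and $Q_1$ are fixed as in Proposition~\ref{prop:gap}, and
\emph{regular} means $\eta$-regular. A circuit \emph{encodes} an operator $X$
if $X$ is its matrix element between ancilla states $|0\rangle$. We use two
facts from~\cite{GSLW}. First, adjoints, products and linear combinations of
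encoded operators can be encoded, the last after division by the sum of the
moduli of the coefficients. Second, if a self-adjoint $X$ is encoded, then so
is $h(X)$, with $O(\deg h)$ calls, for every real even or odd polynomial with
$|h|\le1$ on $[-1,1]$.

A \emph{filter} is a number-preserving operator on the modes of a disc of
radius $O(L)$ that is encoded by a parity-preserving circuit of polylog size.

\begin{lemma}\label{lem:filter}
Let $n\le N$ and $Q=3(n-1)\ge Q_1$. Let $a$ be regular at flux $Q$, on a grid
with polylog many sites per unit disc, and put $\Psi=\Psi_n[a]$. If $F$ is a
filter and $\delta=\|F\Psi\|\ge1/\polylog$, then a patch with the same center
maps $\Psi$ to $F\Psi/\delta$ up to a negligible error, returning its
ancillas to $|0\rangle$.
\end{lemma}

\begin{proof}
On $\Fock(\ell^2(\Lambda))$ consider
\[
\widehat H=H_a+\sum_xc^*\big((1-\Pi)\delta_x\big)\,c\big((1-\Pi)\delta_x\big).
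\]
The sum counts the particles outside $W$ and commutes with $H_a$. Thus
$\widehat H$ has gap at least $\lambda$, its kernel in the $n$-particle
sector is $\mathbb C\Psi$, and each of its terms annihilates $\Psi$.

Cut off the vectors $k^i_y$ and $(1-\Pi)\delta_x$ at distance $CL$, which
causes a negligible error, and group the terms by unit cells. Each group has
range $O(L)$ and polylog norm, and overlaps polylog many others. Let $H_\rho$
be the sum of the groups supported within distance $\rho$ of the center of
$F$. Then $H_\rho\Psi\approx0$. By the Lieb--Robinson bound for lattice
fermions~\cite{NSY}, there is a polylog $\rho$ such that $\widehat H$ and
$H_\rho$ generate the same Heisenberg evolution of $F^*F$ for $|t|\le CL$, up
to a negligible error. For these times,
\[
e^{itH_\rho}F^*F\Psi\approx e^{it\widehat H}F^*F\Psi .
\]
Average over $t$ with a Gaussian of variance $2\tau$, where $\tau$ is a large
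multiple of $L$. For $Y=e^{-\tau H_\rho^2}$ we obtain
\[
Y\Psi\approx\Psi,\qquad
YF^*F\Psi\approx e^{-\tau\widehat H^2}F^*F\Psi\approx\delta^2\Psi .
\]
Put $\Psi'=F\Psi/\delta$ and
\[
X=\tfrac12\big(FY\otimes|1\rangle\langle0|+YF^*\otimes|0\rangle\langle1|\big).
\]
Up to negligible errors, $\Psi|0\rangle\pm\Psi'|1\rangle$ are eigenvectors of
$X$ with eigenvalues $\pm\delta/2$. Take an odd polynomial $h$ of degree
$O(L/\delta)$ with $|h|\le1$ on $[-1,1]$ and $h\approx1$ on
$[\delta/2,1]$~\cite{GSLW}. Only a lower bound on $\delta$ is needed to
choose it. Since $|h'|\le(\deg h)^2$, we get
$h(X)\Psi|0\rangle\approx\Psi'|1\rangle$.

Now $H_\rho$ is a combination of polylog many even Majorana monomials with
polylog coefficients, and $Y$ is approximated by an even polynomial in
$H_\rho$ of polylog degree. Hence a patch encodes $h(X)$, up to a negligible
error. The patch is unitary and $\|h(X)\Psi|0\rangle\|\approx1$, so the part
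of its output with ancillas outside $|0\rangle$ is negligible. Flipping the
last qubit completes the proof.
\end{proof}

Let $\rho$ denote a common bound on the radii of these patches. The inverse
of a patch is a patch, so filters can also be undone. This gives a
\emph{reweighting rule}. Suppose that every weight which agrees at each site
with $a$ or with $a'$ is regular, with $\mu_x\le\frac14$. Then polylog many
layers map $\Psi_n[a]$ to $\Psi_n[a']$.

To see this, change the weight one site at a time. Of two consecutive states,
the one with the smaller weight at $x$ arises from the other by a filter
$s^{\hat n_x}$ with $0\le s\le1$, and $\delta^2\ge\frac12$
by~\eqref{eq:density}. Each change is thus realized by a patch. Color the
sites with polylog many colors so that sites of equal color are more than
$2\rho$ apart, and treat the colors in turn. The patches of one color form a
layer.

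\paragraph{Removing many electrons at once.}
We now prove Theorem~\ref{thm:double} by constructing the inverse circuit.
All fluxes that occur are comparable to $N_1$, so their distances $d$ agree
up to a bounded factor. We work on $\Lambda_{N_2}$ with $p=p^{(N_2)}$. Choose
a constant $r\ge C/\eta$, then $n_0\ge Cr^2+Q_1$, and finally the polylog
length $R=C(\rho+rL)$, each with $C$ large. The main step is a \emph{round}
\begin{equation}\label{eq:round}
\Psi_n[\sqrt p]\longmapsto\Psi_{n-M}[\sqrt p]
\end{equation}
of polylog many layers, for $N_1\le n-M<n\le N_2$ and
$M\le\lceil N_1/R^2\rceil$.

Beltr\'an, Etayo, Marzo and Ortega-Cerd\`a~\cite{BEMO} construct explicit
points $w_1,\dots,w_M$, with mutual angles at least $c/\sqrt M$ and covering
angle at most $C/\sqrt M$, such that uniformly in $x$ and $M$
\begin{equation}\label{eq:BEMO}
\sum_j\log|[w_j,x]|=\log\big(\sqrt M\min_j|[w_j,x]|\big)-\frac M2+O(1).
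\end{equation}
Their spacing is of order $\varrho=\sqrt{n/M}$, and $\varrho\ge R/2$ unless
$M=1$. Set
\[
u^s_j(x)=3\log\max\big(|[w_j,x]|,s\big),\qquad v_j=\sum_{i\le j}u_i^{s_0},
\]
where $s_0=r/\sqrt n$. We claim that the points can be ordered so that every
$v_j$ is $\eta$-Lipschitz on the grid.

Take $s_1=c/\sqrt M$ such that the caps $|[w_i,x]|\le4s_1$ are disjoint. Our
choices ensure $s_0\le s_1$. The functions $u_i^{s_0}-u_i^{s_1}$ have
disjoint supports and are $O(1/r)$-Lipschitz, so it remains to treat the
partial sums of the $u_i^{s_1}$.

By~\eqref{eq:BEMO}, the full sum $u=\sum_iu_i^{s_1}$ has bounded oscillation.
On a cap of angular radius $s_1$, all but $O(1)$ of its terms are smooth, and
their sum has a constant Laplacian of size $O(M)$ on the unit sphere. The
exceptional terms have angular gradient $O(\sqrt M)$. The interior gradient
estimate shows that $u$ has angular gradient $O(\sqrt M)$, that is, $u$ is
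$O(1/\varrho)$-Lipschitz. This settles the case $M=1$.

For $M\ge2$, we have $|\nabla u_i^{s_1}(x)|\le C/\max(\varrho,d(x,w_i))$ with
respect to $d$, and hence $\sum_i|\nabla u_i^{s_1}|^2\le CL/\varrho^2$. The
increments $\Delta_i=u^{s_1}_i(x)-u^{s_1}_i(y)$ therefore satisfy
$\sum_i\Delta_i^2\le CLd(x,y)^2/\varrho^2$. Order the points uniformly at
random. The first $j$ of them have the law of an independent selection with
probability $j/M$, conditioned on its size, which is an event of probability
at least $1/(M+1)$. By Hoeffding's inequality and a union bound, with
probability at least $\frac12$,
\[
\Big|\sum_{i\le j}\Delta_i-\frac jM\big(u(x)-u(y)\big)\Big|
\le\frac{CL}\varrho\,d(x,y)
\]
for all $j$ and all sites $x,y$. This proves the claim. We fix such an order
and extend each $v_j$ from the grid to an $\eta$-Lipschitz function on the
sphere. By~\eqref{eq:sampling}, the weight $a_j=\sqrt p\,e^{v_j}$ is regular
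at flux $Q_j=3(n-j-1)$, with $\mu=(Q_j+1)p$. Write
$\Psi^{(j)}=\Psi_{n-j}[a_j]$.

On the grid we have $a_{j-1}[w_j,\cdot]^3=e^{i\alpha_j}D_ja_j$, where
$\alpha_j$ is real and $D_j=\min(1,|[w_j,\cdot]|/s_0)^3$. Thus
\eqref{eq:flux} and~\eqref{eq:k} give
\begin{equation}\label{eq:step}
c(k^0_{w_j})\,\Psi^{(j-1)}\;\propto\;
\Gamma(e^{i\alpha_j})\,\Gamma(D_j)\,\Psi^{(j)},
\end{equation}
where $k^0_{w_j}$ belongs to the weight $a_{j-1}$. We apply
Lemma~\ref{lem:filter} to each side.

On the right, $\Gamma(D_j)$ is a product of on-site contractions within
distance $O(r)$ of $w_j$, and so it is a filter. By~\eqref{eq:density}, the
expected number of particles within distance $s$ of $w_j$ is at most
$C(s+1/b)^2$. By Markov's inequality, with probability at least $\frac12$
there is no particle within a small constant distance of $w_j$, and there are
at most $Cr^2$ particles where $D_j\ne1$. Hence
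$\|\Gamma(D_j)\Psi^{(j)}\|\ge(c/r)^{Cr^2}$, which is a constant. Let $U_j'$
be the corresponding patch.

On the left, add an auxiliary site of weight zero at $w_j$. The filter
annihilates a particle in the mode $k^0_{w_j}$, cut off at distance $CL$, and
creates it on the auxiliary site. It is encoded after division by a polylog
factor. We obtain a patch $U_j$ once we know that
\begin{equation}\label{eq:lower}
\|c(k^0_{w_j})\Psi^{(j-1)}\|\ge\tfrac12 .
\end{equation}
Then, by~\eqref{eq:step}, the unitary $U_j'^*\Gamma(e^{-i\alpha_j})U_j$ maps
$\Psi^{(j-1)}$ to $\Psi^{(j)}$ with the auxiliary mode occupied, up to a
phase and a negligible error. That mode is not used again.

We prove~\eqref{eq:lower} by induction on $j$. Let $x$ be the site nearest to
$w_j$. By rotation invariance, the one-particle density matrix of $\Psi_n$ is
a multiple of the identity. Hence $\langle\hat n_x\rangle\approx np_x$ in
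$\Psi^{(0)}$, by~\eqref{eq:sampling}. The patches of the earlier steps are
centered at distance at least $c\varrho>3\rho$ from $w_j$, so they commute
with $\hat n_x$, as do the on-site phases. Thus
$\langle\hat n_x\rangle\approx np_x$ in $\Psi^{(j-1)}$ as well. Since
$\mu_x\le3np_x$, \eqref{eq:density} gives
$\|c(k^0_x)\Psi^{(j-1)}\|^2\ge\frac13$ up to a negligible error. Because
$d(x,w_j)=O(1/b)$, \eqref{eq:lower} follows from~\eqref{eq:lip}.

Move all the phases $\Gamma(e^{-i\alpha_j})$ to the end of the circuit. This
conjugates each patch by on-site phases and preserves its support. Patches at
different points $w_j$ are disjoint. Therefore three layers map $\Psi^{(0)}$
to $\Psi^{(M)}$.

By~\eqref{eq:BEMO}, the oscillation of $v_M$ on the grid is $O(L)$. After
subtracting a constant we have $|v_M|\le CL$ there. Decrease $s$ from $1$ to
$0$ in the weight $\sqrt p\,e^{sv_M}$, in steps of size $c\eta/L$. Any
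sitewise mixture of two consecutive weights is regular, since the discrepancy
can be absorbed in $\mu$ as a factor in $[1-\eta/2,1+\eta/2]$. The
reweighting rule completes the round~\eqref{eq:round}.

At most $R^2+1$ rounds lead from $\Phi_{N_2}$ to $\Psi_{N_1}[\sqrt p]$. It
remains to change the grid. On the disjoint union of $\Lambda_{N_2}$ and
$\Lambda_{N_1}$, use the quadrature weights $(1-s)p^{(N_2)}+sp^{(N_1)}$ and
increase $s$ from $0$ to $1$ in steps of size at most $\eta/4$. Both grids
satisfy~\eqref{eq:sampling} at flux $3(N_1-1)$, so all mixtures of
consecutive weights are regular. The reweighting rule now leads to
$\Phi_{N_1}$. This proves Theorem~\ref{thm:double}.\hfill$\square$

\paragraph{Compilation to qubits.}
We deduce Theorem~\ref{thm:main}. Call a circuit \emph{fast} if it has
polylog depth and $N$ times polylog gates. Reversible sorting networks are
fast. They yield a fast conversion between an occupation string and the
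sorted list of its occupied modes. They also allow $N$ registers to query a
table of size $N\polylog$ simultaneously and coherently~\cite{Beals}.

Every layer is fast. Indeed, choose a Jordan--Wigner order in which the modes
of each patch are consecutive. Passing to this order relabels the qubits and
multiplies each occupation string by a sign. The sign is the parity of the
number of swaps made by a sorting network on the new labels of the occupied
modes, so it can be computed, applied and uncomputed by a fast circuit
(cf.~\cite{routing}). All patches of the layer are then executed in parallel.

The map $\Psi_n\mapsto\Gamma(J)\Psi_n\approx\Phi_n$ is fast as well. Convert
the orbital occupations to a sorted list, and antisymmetrize it into $n$
registers by the sorting method of~\cite{Berry}. With random keys of $CL$
bits, collisions are negligible. That method then needs no measurement, and
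it leaves its ancillas in a state independent of the input. On each register
we must apply
\[
Je_k=\sum_j\sqrt{(Q+1)\omega_j}\,|e_k(\theta_j)|\;
|j\rangle\otimes\mathrm{FT}_{m_j}|k\bmod m_j\rangle ,
\]
where $Q=3(n-1)$ and $\mathrm{FT}_m$ is the Fourier transform modulo $m$.
Only the rings satisfying~\eqref{eq:window} matter, and there are $O(b^3)$ of
them. Indeed, if $j<j'$ are two such rings, concavity of the sine gives
\[
\tfrac Q2(\theta_{j'}-\theta_j)(\sin\theta_j+\sin\theta_{j'})\le m_j+m_{j'},
\]
while $m_j\le(b+2)t\sin\theta_j$.

Given $k$, we look up the amplitudes of these rings, prepare the
superposition over $j$, and undo the lookup. Given $j$, the replacement of
$k$ by $k\bmod m_j$ is reversible within the window~\eqref{eq:window}. The
Fourier transform takes polylog many gates~\cite{Kitaev}. Finally, we reverse
the antisymmetrization and the list conversion, now on the labels of the
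sites.

For $N\le n_0$, a circuit of constant size prepares $\Psi_N$. Otherwise we
prepare $\Psi_{n_0}$, map it to $\Phi_{n_0}$, apply Theorem~\ref{thm:double}
$O(\log N)$ times, and map $\Phi_N$ back to $\Psi_N$. This circuit is fast
and its error is negligible.

The patches are specified by one-particle data alone. Their coefficients are
computed to accuracy $e^{-O(L)}$ by linear algebra on $\ell^2(\Lambda)$ and
numerical integration, and the rotation angles for the polynomials are
computed as in~\cite{Haah}. The only random choice is the order of the points
$w_j$, which can be checked and redrawn until it is admissible. All of this
takes expected time polynomial in $N/\varepsilon$. This proves
Theorem~\ref{thm:main}.\hfill$\square$

\paragraph{Discussion.}
The $1/3$ Laughlin state on the sphere has nearly linear circuit complexity,
and it is generated by $O(\log N)$ local doubling steps. Routing the gates on
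a square array of qubits gives a nearest-neighbor circuit of depth
$\sqrt N\polylog(N/\varepsilon)$. Moreover, in the fermionic circuit of
Theorem~\ref{thm:double}, the past light cone of an even observable in a unit
disc contains only polylog many gates. Once the classical description is
known, local correlations of the $N$-electron liquid can therefore be
measured with polylog many qubits.

The bounds are asymptotic, and the constants are far from practical. Our
doubling step has polylogarithmic depth and range. We have not shown that it
can be generated in constant time by a quasi-local Hamiltonian, as envisaged
in~\cite{SM}. Other fillings, states with fractional quasiholes, and the
planar droplet with its gapless edge are not covered by the present proof.

\end{document}
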